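# A dichotomy for Boolean PCSPs with unate polymorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Boolean Promise Constraint Satisfaction Problem (PCSP) whose polymorphisms are all unate is solvable in polynomial time or NP-hard. This extends the dichotomy of Banakh and Kozik for linear threshold polymorphisms, with the same list of tractable cases. It also removes the Rich 2-to-1 Conjecture from the dichotomy of Brakensiek, Guruswami and Sandeep for monotone polymorphisms.

The hardness proof starts from the PCP theorem and parallel repetition. It replaces the usual chain of minors by a cube of minors, in which coordinates are identified one pair at a time, and then applies Lebesgue's covering theorem.

## 1 Introduction

A constraint satisfaction problem (CSP) asks for an assignment of values to variables that satisfies a list of constraints taken from a fixed template. Schaefer [Sch] proved that every Boolean CSP is in P or NP-complete, and Bulatov [Bul] and Zhuk [Zhu] proved the same for all finite domains. The borderline is determined by the polymorphisms of the template.

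In a Promise CSP [AGH] every constraint has a strong and a weak form. The input is promised to be satisfiable in the strong form, and the task is to satisfy it in the weak form. Polymorphisms still determine the complexity [BG, BBKO], but two basic questions are open:

1. Is every Boolean PCSP either tractable or NP-hard?
2. Which properties of polymorphisms force NP-hardness?

We answer the first question for templates with unate polymorphisms. This requires a new approach to the second, which we describe first.

### 1.1 Hardness conditions

The standard hardness conditions select a bounded set of coordinates of each polymorphism and require the selections to be compatible with minors. The multiple choice condition [AGH, BBKO] asks for compatibility with every minor. The layered condition [BWZ] asks for it somewhere along every long chain of minors. The injective layered condition of Banakh and Kozik [BK] considers only chains that keep the selected coordinates apart.

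For monotone functions the natural selection consists of the coordinates of large Shapley value. Brakensiek, Guruswami and Sandeep [BGS] showed that such coordinates survive a random 2-to-1 minor, although a particular minor can destroy them. Their reduction therefore relies on the Rich 2-to-1 Conjecture [BKM]. Proofs of the $d$-to-1 conjectures with perfect completeness have recently been announced [FMW, O2]. To our knowledge the rich version remains open, and we use none of these results.

Instead, we allow the influential coordinates to change. We take $L$ independent Label Cover constraints and carry out their identifications gradually, in random order. This gives a family of minors indexed by an $L$-dimensional cube, with one pair of opposite facets for each constraint. Two facts drive the proof.

- The number of labels that ever become influential on a facet is polylogarithmic in the alphabet size. Parallel repetition makes the soundness small enough to accommodate lists of this size.
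- The regions in which the individual labels are influential, suitably enlarged, cover the cube, and no point lies in more than $L$ of them. By Lebesgue's covering theorem one region meets two opposite facets. Its label satisfies the corresponding constraint.

For unate functions there is a further difficulty: an increasing and a decreasing coordinate may cancel when identified. We exclude this with a preliminary chain of minors, after which only one sign matters.

The preliminary chain uses smoothness [Kho] to keep heavy coordinates apart, following [BK]. The idea of moving between the layers of a Label Cover instance in small steps was suggested by the preprint [O1] on three-colorable graphs. Topological methods, of a different kind, appear in earlier PCSP hardness proofs such as [KOWZ].

### 1.2 Boolean templates

A Boolean function is *unate* if it is monotone or antimonotone in each coordinate. All linear threshold functions and all monotone functions are unate.

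**Theorem 1.1.** *If all polymorphisms of a Boolean template $(\mathbb A,\mathbb B)$ are unate, then $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is solvable in polynomial time or NP-hard.*

The closest earlier results are the following.

- Banakh and Kozik [BK] proved the dichotomy for linear threshold polymorphisms. They asked whether the monotone case can be settled unconditionally.
- Michno [Mic] proved it for bounded-degree polynomial threshold functions with non-negative coefficients. These functions are monotone.
- Brakensiek, Guruswami and Sandeep [BGS] proved it for monotone polymorphisms, assuming the Rich 2-to-1 Conjecture.
- Banakh and Michno [BM] proved, under the same conjecture, that a unate template is hard if every polymorphism has an influential coordinate under a fixed biased measure. They also showed that sharp thresholds make unate templates tractable.

Our classification contains the three dichotomies and makes the unate hardness result unconditional. On the tractable side we follow the sharp-threshold approach of [Kal, BGS, BM], which we need in a stronger form involving random identifications.

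## 2 Preliminaries and notation

A *template* is a pair of similar finite relational structures with a homomorphism $\mathbb A\to\mathbb B$. The decision version of $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is to distinguish inputs that map to $\mathbb A$ from inputs that do not map to $\mathbb B$. The search version is to find a homomorphism to $\mathbb B$ from an input that maps to $\mathbb A$. Our algorithms solve the search version, and our hardness results hold for the decision version.

A *polymorphism* is a homomorphism $\mathbb A^n\to\mathbb B$. A *minor* of a function is obtained by identifying, permuting and adding dummy coordinates. A *minion* is a non-empty set of functions closed under minors; the set $\mathrm{Pol}(\mathbb A,\mathbb B)$ of all polymorphisms is one. A *minion homomorphism* is an arity-preserving map that commutes with taking minors.

For a partition $P$ of the coordinates of $f$, let $f^P$ be the minor whose coordinates are the cells of $P$. We write $P\le P'$ if $P$ refines $P'$. For $S\subseteq V$, let $\Pi_S$ be the partition of $\{0,1\}^V$ into classes of strings that agree outside $S$. We identify its cells with strings in $\{0,1\}^{V\setminus S}$.

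### 2.1 Boolean notation

We identify Boolean inputs with sets of coordinates. A coordinate $i$ is *pivotal* at $x$ if $f(x)\ne f(x\oplus i)$, and *essential* if it is pivotal somewhere. A minion is *unate* if all its members are.

A set $S$ of coordinates is *positive* if $f(y\cup S)\ge f(y\setminus S)$ for all $y$, and *negative* if the reverse inequality always holds. A set can be both. A cell of $P$ that is positive for $f$ is a positive coordinate of $f^P$, and likewise for negative cells.

**Observation 2.1.** *Let $f$ belong to a unate minion.*

1. *Every set of coordinates is positive or negative.*
2. *A disjoint union of positive sets is positive, and likewise for negative sets.*
3. *Removing negative coordinates from a positive set leaves a positive set.*

*Proof.* For the first item, identify the set into one coordinate. For the second, add the sets one at a time. For the third, let $S'$ be what remains of $S$. Then $f(y\cup S')\ge f(y\cup S)\ge f(y\setminus S)\ge f(y\setminus S')$. ∎

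The *basic minions* are the following, together with their negations (obtained by replacing each $f$ with $1-f$):

- the minion of constant $0$ functions;
- $\mathrm{MAX}$ and $\mathrm{MIN}$, generated by all maxima and by all minima;
- $\mathrm{AT}$, generated by the functions $\mathbf 1[x_1-x_2+\dots+x_{2m-1}>0]$;
- $\mathrm{THR}_t$ for real $0<t<1$, generated by the functions $\mathbf 1[x_1+\dots+x_m>mt]$ with $mt\notin\mathbb Z$.

### 2.2 Quoted results

**Theorem 2.2** ([BG, FKOS]; [BK, Appendix D] for irrational $t$). *If $\mathrm{Pol}(\mathbb A,\mathbb B)$ includes a basic minion, then the search version of $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is solvable in polynomial time.*

A *bipartite minor condition* is a finite system of identities, each stating that a function symbol from one set is a specified minor of a symbol from a second, disjoint set.

**Theorem 2.3** ([BBKO, Theorem 3.12]). *Fix a bound on the arities. Distinguishing bipartite minor conditions satisfied by projections from those not satisfiable in $\mathrm{Pol}(\mathbb A,\mathbb B)$ reduces in polynomial time to $\mathrm{PCSP}(\mathbb A,\mathbb B)$.*

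A 3-CNF formula defines a two-prover game $G(r,R)$. The *left question* is a uniformly random $R\times r$ array of clauses. Its set of *positions* is $V=[R]\times[r]\times[3]$. An *edge* consists of the left question, a random row, and a random position in each clause of that row. The other $2r$ positions of that row are *forgotten*. The *right question* consists of the row number, the other rows, and the $r$ variables at the chosen positions.

A legal left answer is a string in $\{0,1\}^V$ satisfying all the clauses. A right answer is any string indexed by the positions that are not forgotten. The provers win if the right answer is the restriction of the left one. Given the left question, each position is forgotten with probability at most $1/R$.

**Theorem 2.4** ([ALMSS, Raz]). *There is $c_0>0$ such that it is NP-hard to distinguish satisfiable formulas from formulas for which every game $G(r,R)$ has value at most $2^{-c_0r}$.*

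The usual statement has $R=1$. The general case follows by conditioning on the row number and the other rows.

**Theorem 2.5** ([BKKKL], [FK, Theorem 3.4]). *For all $\gamma,K>0$ there is $\kappa>0$ with the following property. Let $f$ be a Boolean function on a product of finite probability spaces, with $\gamma\le\Pr[f=1]\le1-\gamma$. Let $K_b$ be the probability that $f$ is non-constant in the $b$-th factor when the other factors are fixed at random. If $\sum_bK_b\le K$, then $\max_bK_b\ge\kappa$.*

**Theorem 2.6** (Lebesgue; see [HW]). *If $[-1,1]^L$ is covered by finitely many open sets and no point lies in more than $L$ of them, then one of the sets meets two opposite facets.*

**Theorem 2.7** (Cairoli [Cai]). *Let $(\mathcal F^1_\tau),\dots,(\mathcal F^m_\tau)$ be independent filtrations with countable index sets, and let $\xi$ be a bounded random variable. Then*
$$\mathbb E\sup_{\tau_1,\dots,\tau_m}\mathbb E\big[\xi\mid\mathcal F^1_{\tau_1}\vee\dots\vee\mathcal F^m_{\tau_m}\big]^2\le4^m\,\mathbb E\,\xi^2 .$$

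## 3 The main results

Let $f$ be unate. Under the measure $\mu_{p,q}$, each positive coordinate is $1$ with probability $p$ and each negative coordinate is $1$ with probability $q$, independently. A coordinate with both signs is not essential, so it may be given either bias. Put
$$\mathrm{Sh}_f(i)=\int_0^1\!\!\int_0^1\Pr_{x\sim\mu_{p,q}}[i\text{ is pivotal at }x]\,dp\,dq .$$
For monotone $f$ this is the Shapley value of $i$. The tractability condition for a unate minion $\mathcal M$ is
$$\forall\varepsilon>0\ \ \exists f\in\mathcal M:\quad\max_i\mathrm{Sh}_f(i)\le\varepsilon .\tag{LOW}$$

**Theorem 3.1.** *Let $(\mathbb A,\mathbb B)$ be a Boolean template such that $\mathrm{Pol}(\mathbb A,\mathbb B)$ is unate.*

- *If LOW holds, then $\mathrm{Pol}(\mathbb A,\mathbb B)$ includes a basic minion and $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is solvable in polynomial time.*
- *If LOW fails, then $\mathrm{Pol}(\mathbb A,\mathbb B)$ includes no basic minion and $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is NP-hard.*

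The hardness half holds over all finite domains.

**Theorem 3.2.** *If $\mathrm{Pol}(\mathbb A,\mathbb B)$ has a minion homomorphism to a unate minion that includes no basic minion, then $\mathrm{PCSP}(\mathbb A,\mathbb B)$ is NP-hard.*

Both theorems are proved in Section 5, using the tools of Section 4. Two technical arguments are placed in the appendices. We first give two families of templates to which Theorem 3.1 applies.

### 3.1 Example 1: ordered templates

If a Boolean template contains the pair of relations $(\le,\le)$, then all its polymorphisms are monotone. We obtain the theorem of [BGS] without its hypothesis.

**Corollary 3.3.** *A Boolean template containing $(\le,\le)$ is tractable if it has polymorphisms whose largest Shapley value is arbitrarily small. Otherwise it is NP-hard.*

### 3.2 Example 2: two-in-four

Consider the pair of relations (2-in-4, not-all-equal). It occurs in the template that separates the injective condition from the layered condition in [BK]. An argument from [BK, Appendix A] shows that it forces unateness.

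Write $\bar a$ for the complement of $a$. Applying a polymorphism $f$ to the rows $a,a,\bar a,\bar a$ gives $f(\bar a)=1-f(a)$. If the first coordinate were neither monotone nor antimonotone, we would have $f(0,a)<f(1,a)$ and $f(0,b)>f(1,b)$ for some $a,b$. Then $f$ would vanish on all four rows $(0,a),(0,\bar a),(1,b),(1,\bar b)$. This is impossible, because every column contains exactly two ones.

**Corollary 3.4.** *Every Boolean template containing the pair (2-in-4, not-all-equal) is tractable or NP-hard, whatever its other relations are.*

## 4 Weights (towards Theorem 3.1)

We work with a truncated version of $\mathrm{Sh}$. Fix $0<\theta<1/2$. For a set $T$ of coordinates, let $x[T]$ be the subcube of inputs that agree with $x$ outside $T$. The *mass* of an event is its $\mu_{p,q}$-probability integrated over $(p,q)\in[\theta,1-\theta]^2$.

Let $I_f(T)$ be the mass of the event that $f$ is non-constant on $x[T]$. The *weight* of a coordinate is $w_f(i)=I_f(\{i\})$, and $i$ is *$\alpha$-heavy* if $w_f(i)\ge\alpha$. The weight of a cell of a partition $P$ means its weight in $f^P$. Replacing $f$ by $1-f$ exchanges the signs and the roles of $p$ and $q$, so it preserves weights.

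**Lemma 4.1.** *Let $f$ belong to a unate minion.*

(a) *$\sum_iw_f(i)\le\sum_i\mathrm{Sh}_f(i)\le2$.*

(b) *For $i\in T$, the event that $i$ is pivotal somewhere on $x[T]$ has mass at most $\theta^{-|T|}w_f(i)$. In particular, $I_f(T)\le\theta^{-|T|}\sum_{i\in T}w_f(i)$.*

(c) *If $i$ has one sign, while $j$ and $\{i,j\}$ both have the opposite sign, then $w_f(i)\le w_f(j)/\theta$.*

(d) *Suppose that every cell of $P$ contains at most one coordinate outside $T$, and has a sign in common with that coordinate. If $i\notin T$ lies in the cell $A$, then $w_{f^P}(A)\ge w_f(i)-I_f(T)/\theta$.*

(e) *If $T$ contains each coordinate independently with probability $\gamma\le\theta$, then $\mathbb E\,I_f(T)\le4\gamma$.*

*Proof.* Let $\Phi(p,q)=\Pr_{\mu_{p,q}}[f=1]$.

(a) Differentiating shows that the expected number of pivotal coordinates is $\partial_p\Phi-\partial_q\Phi$. Its integral over the unit square is at most $2$.

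(b) Every point of the subcube has conditional probability at least $\theta^{|T|}$.

(c) Suppose that $i$ is pivotal at $x$. Then $j$ is pivotal at $x$ or at $x\oplus i$, since otherwise $\{i,j\}$ would act on this subcube strictly with the sign of $i$. Each value of $x_i$ has probability at least $\theta$.

(d) Couple an input $x$ for $f$ and an input $x'$ for $f^P$ so that they agree outside $T$. Suppose that $i$ is pivotal at $x$ but $A$ is not pivotal at $x'$. Then $f$ is non-constant on $x[T]$ or on $(x\oplus i)[T]$. These events have total mass at most $(1+\frac{1-\theta}\theta)I_f(T)$.

(e) The maximum of $f$ on $x[T]$ is attained by setting the positive coordinates of $T$ to $1$ and the negative ones to $0$. The minimum is attained by the opposite setting. So the probability of non-constancy is at most $\Phi(p+\gamma,q-\gamma)-\Phi(p-\gamma,q+\gamma)$. After integration the two terms cancel on the common part of two translated squares, and each square has area at most $4\gamma$ outside the other. ∎

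### 4.1 The "tractable" case

A *random pairing* of $f$ is given by disjoint pairs of coordinates, each consisting of two coordinates with a common sign, and by a probability for each pair. The pairs are identified independently with these probabilities. The *blocks* are the pairs and the remaining single coordinates. In the resulting random minor, the weight of a block is the total weight of its one or two cells.

**Theorem 4.2.** *Let $\mathcal M$ be a unate minion that includes no basic minion. There are $\theta,\varepsilon>0$ such that, for every $f\in\mathcal M$ and every random pairing of $f$, some block has expected weight at least $\varepsilon$.*

*Proof.* Suppose not. For each $n\ge3$ choose $f_n\in\mathcal M$ and a random pairing in which, for $\theta=1/n$, every block has expected weight below $1/n$. The unary minor of $f_n$ is not constant. After passing to a subsequence and possibly negating $\mathcal M$, we may assume that every $f_n$ is idempotent.

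For $a=(p,q)$, let $\Phi_n(a)$ be the probability that the random minor outputs $1$ on an input drawn from $\mu_a$. This is non-decreasing in $p$ and non-increasing in $q$. Write $(p,q)\prec(p',q')$ if $p<p'$ and $q>q'$, and put $\mathbf d=(1,-1)$. The following lemma is proved in Appendix A.

**Lemma 4.3.** *Let $a\prec a'$ lie in $(0,1)^2$ and let $\gamma>0$. For all large $n$, either $\Phi_n(a)\le\gamma$ or $\Phi_n(a')\ge1-\gamma$.*

Pass to a subsequence on which $\Phi_n$ converges at all rational points, with limit $\Phi$. Define two open subsets of $(0,1)^2$:
$$U_1=\{a:\Phi(a')>0\text{ for some rational }a'\prec a\},\qquad U_0=\{a:\Phi(a')<1\text{ for some rational }a'\succ a\}.$$
By Lemma 4.3, $\Phi_n$ tends to $1$ on $U_1$ and to $0$ on $U_0$. Call this limit $\chi$, and put $U=U_0\cup U_1$. Extend it by $\chi(0,0)=0$ and $\chi(1,1)=1$. By the definitions, if $a\notin U$, then all points $\succ a$ lie in $U_1$ and all points $\prec a$ lie in $U_0$.

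**Claim 4.4.** *Let $v_1,\dots,v_m\in[0,1]^2$ have sum $(1,1)$, and suppose that all proper non-empty partial sums lie in $U$. Then the function $S\mapsto\chi(\sum_{i\in S}v_i)$ belongs to $\mathcal M$.*

Sample the pairing of $f_n$ and color the cells independently. A positive cell gets color $i$ with probability equal to the first entry of $v_i$, and a negative cell with probability equal to the second entry. The cells with colors in $S$ form an input with law $\mu_a$, where $a=\sum_{i\in S}v_i$. For large $n$, a union bound over $S$ shows that some coloring defines the required minor.

**Claim 4.5.** *Let $v$ have positive entries. There are no $a,a'$ with $a,\,a+v,\,a',\,a'+v\in U$ such that $\chi(a)<\chi(a+v)$ and $\chi(a')>\chi(a'+v)$.*

Otherwise, sample the pairing and a set $A$ of cells with law $\mu_v$. Among the remaining cells choose $y$ and $y'$ so that they have laws $\mu_a$ and $\mu_{a'}$. Then $y\cup A$ and $y'\cup A$ have laws $\mu_{a+v}$ and $\mu_{a'+v}$. For large $n$, with positive probability $f_n$ agrees with $\chi$ on all four inputs. Then $A$ is neither positive nor negative, contrary to Observation 2.1.

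Now let $G=\{s\in(0,1):(s,s)\notin U\}$, a closed subset of $(0,1)$. We show that it is periodic: if $s_0,s_0+u\in G$ with $u>0$, and $s,s+u\in(0,1)$, then $s\in G$ if and only if $s+u\in G$.

For small $\sigma>0$ put $v^\pm=(u,u)\pm2\sigma\mathbf d$. Adding $v^+$ to $(s_0,s_0)-\sigma\mathbf d$ increases $\chi$, and adding $v^-$ to $(s_0,s_0)+\sigma\mathbf d$ decreases it. Suppose that exactly one of $s,s+u$ lies in $G$. Near the other diagonal point $\chi$ is constant. Shift the diagonal point corresponding to $G$ by $\pm\sigma\mathbf d$ so that $\chi$ takes the opposite value there. Steps $v^+$ and $v^-$ that start at the shifted point (if $s\in G$) or end there (if $s+u\in G$) then change $\chi$ in the same direction. One of them contradicts Claim 4.5.

*Suppose that $G$ is infinite.* Then it has arbitrarily small periods, so it is dense and equals $(0,1)$. Hence $\chi(p,q)=\mathbf 1[p>q]$ off the diagonal. Fix $m\ge2$ and a small $\sigma>0$. Apply Claim 4.4 to
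$$m\text{ copies of }\frac{(1,1)}{2m-1}+\frac{\sigma\mathbf d}{m}\qquad\text{and}\qquad m-1\text{ copies of }\frac{(1,1)}{2m-1}-\frac{\sigma\mathbf d}{m-1}.$$
A proper non-empty partial sum with $i$ vectors of the first kind and $j$ of the second has $p-q=2\sigma(\frac im-\frac j{m-1})$. This is non-zero, and it is positive exactly when $i>j$. Thus $\mathrm{AT}\subseteq\mathcal M$.

*Suppose that $G$ is finite.* For every large prime $m$, Claim 4.4 applies to $m$ copies of $(1/m,1/m)$. It gives a symmetric, idempotent, unate function, which must be $\mathbf 1[\sum_i x_i\ge k_m]$ for some $1\le k_m\le m$. Along a subsequence, $k_m/m$ tends to some $t$. Identify the coordinates into a fixed number of almost equal groups. For large $m$ this produces any given generator of $\mathrm{MAX}$ if $t=0$, of $\mathrm{MIN}$ if $t=1$, and of $\mathrm{THR}_t$ otherwise.

In both cases $\mathcal M$ includes a basic minion, a contradiction. ∎

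### 4.2 The "hard" case

In this subsection $\mathcal M,\theta,\varepsilon$ are as in Theorem 4.2. The empty pairing shows that every member of $\mathcal M$ has an $\varepsilon$-heavy coordinate.

The first tool removes cancellations. For integers $M\ge5$ and $C\ge1$ put
$$\varepsilon'=\frac{\varepsilon\theta^2}{3},\qquad\beta=\frac{\varepsilon'\theta^{M+1}}{3M},\qquad\zeta=\frac{\beta\,\theta^{(M+1)C}}{(M+1)C}.$$
It will matter that $\beta$ does not depend on $C$.

**Theorem 4.6.** *Let $f\in\mathcal M$, and let $Q_1\le\dots\le Q_M\le Z$ be partitions of its coordinates, with $Q_1$ discrete. Assume that:*

(i) *every $Q_M$-cell has at most $C$ elements;*

(ii) *for each $j$, no $Q_M$-cell contains two $\zeta$-heavy $Q_j$-cells;*

(iii) *for $i\ne j$, no $Z$-cell contains both a $\beta$-heavy $Q_i$-cell and a $\beta$-heavy $Q_j$-cell.*

*Then the following holds for $f$ or for $1-f$: in every partition $P$ with $Q_M\le P\le Z$, every cell that is not positive has weight at most $2/(\theta M)$.*

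*Proof.* We first show that a heavy cell can be made to dictate the output.

**Claim 4.7.** *Let $1\le m\le M$. Let $B_0,\dots,B_m$ be disjoint sets, each a union of $Q_j$-cells inside one $Q_M$-cell. Suppose that $B_0$ contains a $Q_j$-cell $c$ of weight at least $\alpha\ge\varepsilon'$, and that all $Q_j$-cells in $B_1,\dots,B_m$ have weight below $\alpha\theta^{m+1}/(3m)$. Then there is a set $y$, disjoint from all $B_i$, such that*
$$f\Big(y\cup\bigcup_{i\in S}B_i\Big)=\begin{cases}\mathbf 1[0\in S]&\text{if $c$ is positive,}\\ \mathbf 1[0\notin S]&\text{if $c$ is negative.}\end{cases}$$

We work in $f^{Q_j}$. Let $T$ consist of the cells in $\bigcup_iB_i$ other than $c$. Let $T_1$ be its $\zeta$-heavy members and $T_2$ the rest. By (ii), $T_1$ has at most $m$ members and none lies in $B_0$. By (i), $|T|+1\le(M+1)C$.

Suppose that a member of $T$ is pivotal somewhere on $x[T\cup\{c\}]$. Then either a member of $T_2$ is pivotal somewhere on that subcube, or a member of $T_1$ is pivotal somewhere on $x[T_1\cup\{c\}]$. By Lemma 4.1(b), these events have total mass at most $\beta+\alpha/3<\alpha$. So there is an $x$ at which $c$ is pivotal and the function is independent of $T$ throughout $x[T\cup\{c\}]$. Taking $y=x\setminus\bigcup_iB_i$ proves the claim.

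For each $j$ choose an $\varepsilon$-heavy $Q_j$-cell $c_j$, and let $A_j$ be the $Q_M$-cell containing it. By (iii), the sets $A_j$ lie in distinct $Z$-cells, and $A_i$ contains no $\beta$-heavy $Q_j$-cell when $i\ne j$. Claim 4.7 gives a context $y_j$ in which $A_j$ dictates the output regardless of the other $A_i$.

In the contexts $y_i$ and $y_j$, the set $A_i\cup A_j$ acts strictly with the signs of $c_i$ and $c_j$ respectively. By Observation 2.1 these signs agree. Negating $f$ if necessary, we have
$$f\Big(y_j\cup\bigcup_{i\in S}A_i\Big)=\mathbf 1[j\in S]\qquad\text{for all }j\in[M],\ S\subseteq[M].$$
In particular every $A_j$ is positive.

Let $N$ be the set of coordinates outside $A_1,\dots,A_M$ that are not positive. Call $E\subseteq N$ *small* if $A_j\cup E$ is positive for every $j$. We show that every subset of $N$ is small.

*Singletons are small.* Let $e\in N$, and let $\hat e$ be its $Q_M$-cell. Suppose that $w_f(e)\ge\varepsilon'$. By (iii), Claim 4.7 applies to $(\hat e,A_2)$ at level $1$ and to $(A_2,\hat e)$ at level $2$. It shows that $\hat e\cup A_2$ is neither positive nor negative, which is impossible. So $w_f(e)<\varepsilon'$. Claim 4.7 for $(A_1,\{e\})$ at level $1$ now shows that $A_1\cup\{e\}$ is positive.

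Suppose that $A_j\cup\{e\}$ is negative for some $j\ne1$, and write $y=y_j$. If $e\in y$, then
$$1=f(y\cup A_j)\le f(y\setminus\{e\})\le f(y\cup A_1)=0.$$
If $e\notin y$, then
$$1=f(y\cup A_j)\le f(y\cup A_j\cup A_1\cup\{e\})\le f(y\cup A_1)=0.$$
Both are absurd, so $\{e\}$ is small.

*A disjoint union $E$ of two small sets is small.* Fix $j$ and write $y=y_j$. Choose four other indices and group the corresponding sets $A_i$ into two unions $\Gamma$ and $\Gamma'$ of two sets each. By Observation 2.1, both $\Gamma\cup E$ and $\Gamma'\cup E$ are positive. If $A_j\cup E$ were negative, then
$$\begin{aligned}1=f(y\cup A_j)&\le f((y\setminus E)\cup A_j)\le f(y\cup E\cup A_j\cup\Gamma)\\&\le f((y\setminus E)\cup\Gamma)\le f(y\cup E\cup\Gamma\cup\Gamma')\le f(y\cup\Gamma\cup\Gamma')=0.\end{aligned}$$
The first and last inequalities hold because $E$ consists of negative coordinates. The middle three use the signs of $\Gamma\cup E$, $A_j\cup E$ and $\Gamma'\cup E$, in that order.

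Finally, let $Q_M\le P\le Z$, and let $\Gamma_j$ be the $P$-cell containing $A_j$. These $M$ cells are distinct. Each is a union of $A_j$, a subset of $N$ and positive coordinates, so each is positive. If a cell $B$ is not positive, then it is none of the $\Gamma_j$, and $\Gamma_j\cup B$ is positive for the same reason. By Lemma 4.1(c), $w_{f^P}(B)\le w_{f^P}(\Gamma_j)/\theta$ for every $j$. Summing over $j$ and using Lemma 4.1(a) finishes the proof. ∎

The second tool is the cube of minors. Put
$$L=\lceil16/\varepsilon\rceil,\qquad\eta=\frac{\varepsilon\,\theta^{2L+2}}{20L}.$$

**Theorem 4.8.** *There is a constant $K$, depending only on $\theta$ and $\varepsilon$, with the following property. Let $g\in\mathcal M$ have coordinate set $\{0,1\}^V$. Let $W_1,\dots,W_L$ be disjoint, non-empty, linearly ordered subsets of $V$ with union $W$. For each $k\in[L]$ one can define a random list $\mathcal A_k$ of $\Pi_{W\setminus W_k}$-cells and a random list $\mathcal B_k$ of $\Pi_W$-cells such that:*

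1. *The lists $\mathcal A_k$ and $\mathcal B_k$ are independent. The law of $\mathcal A_k$ is determined by $g$ and $(W_l)_{l\ne k}$. The law of $\mathcal B_k$ is determined by $g^{\Pi_{W_k}}$ and $(W_l)_{l\ne k}$. Every member of $\mathcal A_k$ contains an essential coordinate of $g$.*
2. *Every list has expected size at most $K|V|^{2L}$.*
3. *Suppose that, for $g$ or for $1-g$, every non-positive cell of every partition $P\le\Pi_W$ has weight at most $\eta$. Then there is always a $k$ for which a member of $\mathcal A_k$ is contained in a member of $\mathcal B_k$.*

*Proof.* We name each face of $[-1,1]^L$ by its center $\varphi\in\{-1,0,1\}^L$, and put
$$U_\varphi=\bigcup_{k:\,\varphi_k\ne-1}W_k .$$
If $\psi$ is a subface of $\varphi$, then $U_\psi\subseteq U_\varphi$. Order $W$ by listing $W_1,\dots,W_L$ in turn.

For each face $\varphi$, independently, we form a random sequence $X^\varphi$ of edges of the hypercube $\{0,1\}^V$. Go through the directions $i\in U_\varphi$ in order, and for each one list all edges in direction $i$ in a uniformly random order. A set of edges *generates* the partition into its connected components. The whole of $X^\varphi$ generates $\Pi_{U_\varphi}$.

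Let $F$ be a facet. An *$F$-state* is a partition generated by the whole of $X^\psi$ together with initial segments of $X^{\varphi_1},\dots,X^{\varphi_m}$, where $\psi\subsetneq\varphi_1\subsetneq\dots\subsetneq\varphi_m$ are faces of $F$. The *list of $F$* consists of the $\Pi_{U_F}$-cells that contain an $\eta$-heavy cell of some $F$-state. Let $\mathcal A_k$ be the list of the facet $s_k=-1$, and $\mathcal B_k$ the list of the facet $s_k=1$.

*Item 1.* Opposite facets have no common face, so their lists are independent. The sequences on the facet $s_k=-1$ do not involve $W_k$. On the facet $s_k=1$, every state is coarser than $\Pi_{W_k}$. After passing to $\{0,1\}^{V\setminus W_k}$, the edges with directions in $W_k$ disappear. In every other direction, the images of the edges first appear in a uniformly random order. So the law of $\mathcal B_k$ depends only on the stated data. Lastly, a cell of positive weight contains an essential coordinate.

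*Item 2* is proved in Appendix B.

*Item 3.* Fix all the sequences $X^\varphi$. Negating $g$ if necessary, assume that non-positive cells have weight at most $\eta$. Call the cells of $\Pi_W$ *labels*. For $P\le\Pi_W$ and a label $z$, let $h_P(z)$ be the largest weight of a $P$-cell inside $z$. Then $\sum_zh_P(z)\le2$.

In the barycentric subdivision of the cube, each point has a unique expression $s=\sum_\varphi\alpha_\varphi(s)\varphi$ as a convex combination supported on a chain of faces. The functions
$$\rho_\varphi(s)=\alpha_\varphi(s)\big/\max_\psi\alpha_\psi(s)$$
are continuous. Let $n_\varphi$ be the length of $X^\varphi$. At the point $s$, switch on the $i$-th edge of $X^\varphi$ with probability $n_\varphi\rho_\varphi(s)-i+1$, truncated to $[0,1]$, independently for all $\varphi$ and $i$. The edges switched on generate a random partition $\mathbf P_s\le\Pi_W$. We call its possible values the *outcomes* at $s$. Outcomes at a point of a facet $F$ are $F$-states.

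An edge of one of the sequences is *undecided* at $s$ if its probability lies strictly between $0$ and $1$. At most $L+1$ of the numbers $\rho_\varphi(s)$ are non-zero, and one of them equals $1$. So at most $L$ edges are undecided. A label is *crowded* at $s$ if it contains at least two undecided edges, counted with multiplicity.

Let $O_z$ be the set of points $s$ satisfying at least one of the following conditions:

- (α) $\mathbb E\,h_{\mathbf P_s}(z)>\varepsilon/4$;
- (β) $z$ is crowded at $s$, and $h_P(z)\ge\eta$ for some outcome $P$ at $s$.

The expectation in (α) is continuous in $s$. Under a small change of $s$, undecided edges stay undecided and outcomes remain outcomes. Hence $O_z$ is open. At any point, fewer than $8/\varepsilon\le L/2$ labels satisfy (α), and at most $L/2$ labels are crowded. So no point lies in more than $L$ of the sets $O_z$.

We next show that these sets cover the cube. Fix $s$ and assume that no label satisfies (β). Let $P$ be the outcome with all undecided edges off. Call an undecided edge *plain* if its label is not crowded and it joins two distinct positive cells of $P$. The plain edges lie in distinct labels, so they define a random pairing of $g^P$. Let $\mathbf P'$ be obtained from $P$ by adding the plain edges that are switched on. A block has at most two cells, so Theorem 4.2 gives a label $z$ with
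$$\mathbb E\,h_{\mathbf P'}(z)\ge\varepsilon/2 .$$

Fix the coin tosses, and write $P'$ and $P''$ for the values of $\mathbf P'$ and $\mathbf P_s$. We define a set $T$ of $P'$-cells. For each non-plain undecided edge joining two distinct cells $A$ and $B$, do the following.

- If its label is crowded, put both cells in $T$. They have weight below $\eta$, because $P'$ is an outcome and (β) fails.
- If its label is not crowded, at least one of the cells is non-positive. Put each non-positive one in $T$; it has weight at most $\eta$. If $A\cup B$ is non-positive, put both cells in $T$. A positive cell added in this way has weight at most $\eta/\theta$, by Lemma 4.1(c).

Thus $|T|\le2L$, and all members of $T$ have weight at most $\eta/\theta\le\varepsilon/10$. By Lemma 4.1(b),
$$I_{g^{P'}}(T)/\theta\le2L\,\theta^{-2L-2}\eta=\varepsilon/10 .$$
Every $P''$-cell contains at most one $P'$-cell outside $T$, and has a sign in common with it. Consider the heaviest $P'$-cell in $z$. Either it belongs to $T$, or Lemma 4.1(d) applies to it. In both cases $h_{P''}(z)\ge h_{P'}(z)-\varepsilon/10$. Taking expectations shows that $z$ satisfies (α).

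By Theorem 2.6, some $O_z$ meets both facets $s_k=-1$ and $s_k=1$, for some $k$. At every point of $O_z$, some outcome has an $\eta$-heavy cell inside $z$. Hence $z\in\mathcal B_k$, and $z$ contains a member of $\mathcal A_k$. ∎

## 5 A proof of Theorem 3.1

### 5.1 Tractability of Theorem 3.1

Let $\mathcal M$ be a unate minion. If it includes no basic minion, then Theorem 4.2 with the empty pairing shows that LOW fails.

Conversely, LOW holds in every basic minion. For constants this is immediate. In the other cases the coordinates of each generator fall into one or two symmetry classes, whose sizes tend to infinity with the arity. By Lemma 4.1(a), a coordinate in a class of size $m$ has $\mathrm{Sh}$ at most $2/m$.

So LOW holds exactly when $\mathcal M$ includes a basic minion, and in that case Theorem 2.2 provides the algorithm.

### 5.2 Hardness of Theorem 3.1

It remains to prove Theorem 3.2. Let $\mathcal M$ be the unate minion in its statement.

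**Constants.** Take $\theta,\varepsilon$ from Theorem 4.2 and $L,\eta,K$ from Theorem 4.8. Then choose the following, in this order.

1. An integer $M\ge5$ with $2/(\theta M)\le\eta$. This determines $\beta$.
2. An integer $r_0$ with $M^2(2/\beta)^2\,2^{-c_0r_0}\le0.1$. Put $C=4^{r_0(M-1)}$, which determines $\zeta$.
3. An integer $R$ with $M(2/\zeta)^2/R\le0.1$.
4. An integer $r$ with $2^{-c_0r}<0.7/(L\ell^2)$, where
$$\ell=20LK\big(3(M-1)Rr_0+3Lr\big)^{2L}.$$

The last choice is possible because $\ell$ is a polynomial in $r$.

**The reduction.** Given a formula as in Theorem 2.4, take copies $G_1,\dots,G_{M-1}$ of $G(r_0,R)$ and copies $H_1,\dots,H_L$ of $G(r,1)$. For each tuple $\mathbf q$ consisting of one question, left or right, from each game, introduce a symbol $f_{\mathbf q}$. Its coordinates are the tuples of legal answers to $\mathbf q$.

Consider a tuple of edges, one from each game, and a non-empty set $S$ of games. Let $\mathbf u$ be the tuple of left questions, and obtain $\mathbf q$ from $\mathbf u$ by passing to the right questions in $S$. We require that $f_{\mathbf q}$ be the minor of $f_{\mathbf u}$ under the map that restricts the answers in $S$.

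These identities form a bipartite minor condition of polynomial size and bounded arity. If the formula is satisfiable, the projections selected by a satisfying assignment satisfy it. By Theorem 2.3, it suffices to show that otherwise the condition has no solution in $\mathrm{Pol}(\mathbb A,\mathbb B)$. Such a solution would give one in $\mathcal M$.

**Soundness.** Assume that the games have the small values given by Theorem 2.4, and that the condition has a solution in $\mathcal M$. Add dummy coordinates for the illegal left answers, so that every function is indexed by all strings on its positions. The identities still hold, and essential coordinates consist of legal answers.

We use the standard decoding argument. When playing one game, the provers may share random edges of all the other games. Suppose that with probability $\delta$ they produce lists of size at most $\ell'$ containing a winning pair of answers. By answering at random from these lists, they win with probability at least $\delta/\ell'^2$.

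Draw an edge of each game independently, and let $f=f_{\mathbf u}$. Let $D_j$ be the set of positions forgotten in $G_j$, and $W_k$ the set forgotten in $H_k$, in its natural order. Put
$$Q_j=\Pi_{D_1\cup\dots\cup D_{j-1}},\qquad Z=\Pi_{D_1\cup\dots\cup D_{M-1}\cup W_1\cup\dots\cup W_L}.$$
Then $f^{Q_j}$ is the function assigned to the tuple with right questions in exactly $G_1,\dots,G_{j-1}$. We check the hypotheses of Theorem 4.6.

Condition (i) holds by the choice of $C$.

For (ii), fix all left questions and the edges of $G_1,\dots,G_{j-1}$. This fixes $f^{Q_j}$, which has at most $2/\zeta$ coordinates that are $\zeta$-heavy. Two of them differ in some position. They lie in the same $Q_M$-cell only if that position is forgotten in one of $G_j,\dots,G_{M-1}$, which has probability at most $1/R$. So (ii) fails with probability at most $0.1$.

For (iii), fix $i<j$ and consider the game $G_i$. The left prover knows $f^{Q_i}$ and the right prover knows $f^{Q_j}$. Each lists the $G_i$-parts of the $\beta$-heavy coordinates of their function; there are at most $2/\beta$ of these. If (iii) fails for $i,j$, the lists contain a winning pair. Summing over $i<j$, we see that (iii) fails with probability at most $M^2(2/\beta)^2\,2^{-c_0r_0}\le0.1$.

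By Theorem 4.6, with probability at least $0.8$ the function $g=f^{Q_M}$ and the sets $W_1,\dots,W_L$ satisfy the hypothesis of item 3 of Theorem 4.8. Generate the $2L$ lists of that theorem. By item 2 and Markov's inequality, all of them have size at most $\ell$ with probability at least $0.9$. Hence there is a fixed $k$ for which, with probability at least $0.7/L$, both $\mathcal A_k$ and $\mathcal B_k$ have size at most $\ell$ and a member of $\mathcal A_k$ is contained in a member of $\mathcal B_k$.

In the game $H_k$, the left prover knows $g$ and the right prover knows $g^{\Pi_{W_k}}$. Both know $W_l$ for $l\ne k$. By item 1 they can sample $\mathcal A_k$ and $\mathcal B_k$ with private randomness, and obtain the correct joint law. The $H_k$-part of a member of $\mathcal A_k$ is a legal left answer. If that member is contained in a member of $\mathcal B_k$, the two $H_k$-parts form a winning pair.

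So $H_k$ has value at least $0.7/(L\ell^2)>2^{-c_0r}$, a contradiction. This proves Theorem 3.2, and with it Theorems 3.1 and 1.1. ∎

## 6 Conclusions

The tractable cases identified in [BK] for linear threshold polymorphisms are, unless P = NP, the only tractable cases among all unate templates. No conjecture beyond P ≠ NP is needed, and in particular none is needed for monotone templates.

The full Boolean dichotomy remains open, as does the case of general bounded-degree polynomial threshold functions. Our cube argument needs influential coordinates to be stable under sparse identifications. We derive this from unateness in Lemma 4.1(e), and a substitute for that estimate would be a natural first step towards other classes.

We also do not know whether every hard unate minion satisfies the injective layered condition. Finally, our lists are unbounded, so the proof uses the exponential decay in parallel repetition. Can the same dichotomy be proved without the PCP theorem?

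## A Sharp thresholds

We prove Lemma 4.3. By monotonicity we may move $a'$ towards $a$ and assume that $a'=a+\rho\mathbf d$ with $\rho>0$. Choose $\sigma>0$ so that both points lie in $[\sigma,1-\sigma]^2$. Suppose that $n\ge1/\sigma$ and
$$\gamma<\Phi_n(a)\le\Phi_n(a')<1-\gamma .$$

Including the randomness of the pairing, the input to $f_n$ has a product distribution over the blocks. For a block $b$, define two functions of $(p,q)$:

- $J_b$ is the expected number of pivotal cells in $b$;
- $K_b$ is the probability that $f_n$ changes when $b$ is switched from all zeros to all ones.

The coordinates of $b$ have a common sign, so $K_b$ is the quantity in Theorem 2.5. If the switch changes $f_n$, then one of the steps $00\to10\to11$ does. Hence $J_b\ge\sigma K_b$ on $[\sigma,1-\sigma]^2$. As in Lemma 4.1(a), the derivative of $\Phi_n$ in direction $\mathbf d$ is $\sum_bJ_b$.

Divide the segment from $a$ to $a'$ into $k$ equal pieces. On one piece $\Phi_n$ increases by at most $1/k$. By the mean value theorem, that piece contains a point $a_0$ at which $\sum_bJ_b\le1/\rho$, and so $\sum_bK_b\le1/(\rho\sigma)$. Theorem 2.5 gives a block $b$ with $K_b(a_0)\ge\kappa$, where $\kappa>0$ depends on neither $n$ nor $k$.

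Let $D$ be the axis-parallel square that has this piece as a diagonal. Couple the inputs for all points of $D$ as follows. Use the same pairing throughout, give each cell a uniform number in $[0,1]$, and set the cell to $1$ when this number is below its bias. For every $a_1\in D$, the values of $f_n$ at $a_0$ and at $a_1$ lie between its values at the two ends of the piece. They therefore differ with probability at most $1/k$.

Independently of the other blocks, $b$ is all zeros in both inputs with probability at least $\sigma^2$. The same holds for all ones. It follows that
$$|K_b(a_1)-K_b(a_0)|\le\frac2{k\sigma^2}.$$
Fix $k$, independently of $n$, so that the right side is at most $\kappa/2$. Then the expected weight of $b$ is at least
$$\int_DJ_b\ge\frac{\sigma\kappa}2\Big(\frac\rho k\Big)^2 .$$
For large $n$ this exceeds $1/n$, contrary to the choice of $f_n$. ∎

## B Short lists

We prove item 2 of Theorem 4.8. Implied constants depend only on $\theta$ and $\varepsilon$.

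Fix a facet $F$ and a chain $\psi\subsetneq\varphi_1\subsetneq\dots\subsetneq\varphi_m$ of its faces. We may omit faces whose initial segments are empty. For each $j$, fix the direction $i_j$ in which the initial segment of $X^{\varphi_j}$ ends. There are $O(|V|^L)$ such choices. It suffices to show that each choice contributes $O(|V|^L)$ members to the list in expectation.

Let $S$ consist of $U_\psi$ and all directions that precede $i_j$ in $X^{\varphi_j}$, for some $j$. Discard the indices $j$ with $i_j\in S$, and keep the name $m\le L$ for the number that remain. The states in question arise from $\Pi_S$ by adding, for each $j$, an initial segment of a random ordering of the direction-$i_j$ edges of $\{0,1\}^{V\setminus S}$. These $m$ orderings are uniform and independent.

Realize the orderings by independent exponential clocks of rate $1$, one for each $j$ and each edge in direction $i_j$. For $\tau\in[0,\infty)^m$, let $P_\tau$ be the state in which, for each $j$, the edges whose clocks have rung by time $\tau_j$ are present. Let $\mathcal F_\tau$ be the history of the clocks up to these times. It is the join of $m$ independent filtrations.

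Put $\lambda=2|V|+L$. There are at most $L2^{|V|}$ clocks, and the list always has at most $2^{|V|}$ members. So the event that some clock has not rung before time $\lambda$ contributes at most $L4^{|V|}e^{-\lambda}\le1$ to the expectation. Outside this event, almost surely every state equals $P_\tau$ for a rational $\tau\in[0,\lambda]^m$.

Put $\gamma=\theta\eta/10$, and choose $\delta$ with $1/\delta$ an integer and $L2^L\delta\le\gamma^{2^L}$. Divide $[0,\lambda]^m$ into $O(|V|^L)$ boxes of side $\delta$. Fix one box, and let $\tau^+$ be its upper corner. For a $\Pi_{U_F}$-cell $z$, let $\xi_z$ be the largest weight of a $P_{\tau^+}$-cell inside $z$.

**Claim B.1.** *Let $\tau$ lie in the box. If $z$ contains an $\eta$-heavy cell $A$ of $P_\tau$, then $\mathbb E[\xi_z\mid\mathcal F_\tau]\ge\eta/2$.*

*Proof.* Call the cells of $\Pi_{S\cup\{i_1,\dots,i_m\}}$ *groups*. Every edge with a clock lies inside a group. Each group contains at most $2^L$ cells of $P_\tau$ and at most $L2^L$ clocks.

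Condition on $\mathcal F_\tau$, and call a group *touched* if one of its clocks rings between $\tau$ and $\tau^+$. The clocks are memoryless, so groups are touched independently, each with probability at most $L2^L\delta\le\gamma^{2^L}$.

Let $T$ be the set of $P_\tau$-cells in touched groups. A random set that includes each cell independently with probability $\gamma$ contains all cells of a given group with probability at least $\gamma^{2^L}$. Hence it stochastically dominates $T$. Lemma 4.1(e) gives
$$\mathbb E\big[I_{g^{P_\tau}}(T)\mid\mathcal F_\tau\big]\le4\gamma .$$
Cells outside $T$ remain cells of $P_{\tau^+}$, and $A\in T$ with probability at most $\gamma$. By Lemma 4.1(d),
$$\mathbb E[\xi_z\mid\mathcal F_\tau]\ge(1-\gamma)\eta-4\gamma/\theta\ge\eta/2 .\qquad∎$$

By the claim, Markov's inequality and Theorem 2.7, the probability that a rational point of the box puts $z$ on the list is at most
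$$\frac4{\eta^2}\,\mathbb E\sup_\tau\mathbb E[\xi_z\mid\mathcal F_\tau]^2\le\frac{4^{L+1}}{\eta^2}\,\mathbb E\,\xi_z^2 .$$
By Lemma 4.1(a), $\sum_z\xi_z^2\le\sum_z\xi_z\le2$. So each box contributes at most $2\cdot4^{L+1}/\eta^2$ members in expectation. Summing over the boxes, and then over the chains and directions, gives the bound $K|V|^{2L}$. ∎
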